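\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bits}{\{0,1\}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\ACC}{\mathsf{ACC}^0}
\newcommand{\TC}{\mathsf{TC}^0}
\newcommand{\MOD}{\mathsf{MOD}}
\newcommand{\NOR}{\mathsf{NOR}}
\newcommand{\agr}{\mathsf{agreement}}
\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Pseudorandom Functions in $\ACC$ and the Limits of Learning\\ in the Large Error Regime}
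\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct strong pseudorandom functions in polynomial-size $\ACC$ whose entire truth tables are indistinguishable from random in time $2^{O(n)}$. Security follows from the hardness of decoding random quasi-abelian codes with polylogarithmically many errors. This is a form of Ring-LPN used in secure computation, and we need only its search version. For the usual instantiations, the circuits lie in $\AC[6]$. To our knowledge, earlier candidates with this level of security in $\ACC$ rested on conjectures about the candidates themselves.

Under this assumption there are no natural proofs against $\ACC$. Moreover, every algorithm that learns $\ACC$ to agreement $1/2+\gamma$ needs time at least $\gamma^2 2^n/4-n^2$, even with membership queries. The quantum form of the assumption gives the same bound for quantum learners. Thus Oliveira's quantum learner for arbitrary Boolean functions is optimal for $\ACC$ up to a factor $\poly(n)$ at every advantage, and his question about polynomial-time learning with advantage $n^{\omega(1)}2^{-n/2}$ has a negative answer for $\ACC$.

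The main ingredient is an unconditional amplification theorem. If a function family looks random on a random constant fraction of its domain, however small, then an $\AC$ combination of independent copies looks random on the whole domain.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

This paper asks whether constant-depth circuits with modular gates are any easier to learn than arbitrary Boolean functions. We work under the uniform distribution and allow the advantage $\gamma$ over random guessing to be exponentially small.

\paragraph{Learning and Circuit Lower Bounds.}
Oliveira~\cite{Oli26} recently showed that \emph{every} function on $n$ bits can be learned from quantum examples to agreement $1/2+\gamma$ in time $\poly(n)\cdot\gamma^2 2^n$, for all $\gamma\ge 2^{-n/2}$. A small improvement for a specific circuit class would have a large payoff. By~\cite{OS17,AGGOS21}, a quantum learner for a typical class $\mathcal C$ with running time
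\begin{equation}\label{eq:nontrivial}
T(n)\le \gamma(n)^2\,2^n/n^{\omega(1)}
\end{equation}
yields lower bounds for $\mathsf{BQE}$ against $\mathcal C$. We call such a learner \emph{nontrivial}. Since $\mathsf{BQE}\nsubseteq\ACC$ is open, Oliveira asks whether $\ACC$, or the class $\TC_2$ of depth-two threshold circuits, can be learned in polynomial time with advantage $n^{\omega(1)}2^{-n/2}$. Goldberg, Nanashima, and Oliveira~\cite[Section~7.3]{GNO26} similarly ask for a nontrivial learner for functions approximated by low-degree torus polynomials.

\paragraph{Natural Proofs and $\ACC$.}
An older question lies behind these. A nontrivial learner distinguishes the truth tables of small circuits from random strings, so it cannot exist for a class containing sufficiently strong pseudorandom functions (PRFs). This is the natural proofs barrier of Razborov and Rudich~\cite{RR97}. For prime $p$, the class $\AC[p]$ has natural proofs and a quasi-polynomial-time learner~\cite{CIKK16}. The class $\TC$ contains strong PRFs under number-theoretic and lattice assumptions~\cite{NR04,BPR12}. Between them lies $\ACC$. Here Williams' lower bound~\cite{Wil14} relies on diagonalization, and the evidence for a barrier has consisted of heuristic candidates~\cite{BIPSW18}.

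\paragraph{Our Approach in a Nutshell.}
We place $\ACC$ behind the barrier by a reduction from a decoding problem. The natural instances of that problem contain an exponentially long random string, which no small circuit can store. We refresh this string repeatedly, each time with a short key, in a way that preserves its apparent randomness. After polynomially many refreshes the result no longer depends on the original string, and all the refreshes together can be evaluated in constant depth.

\subsection{Results}

Throughout, an algorithm is \emph{efficient} if it runs in time $2^{O(n)}$, which is polynomial in the length of a truth table. A quantity is \emph{negligible} if it is $2^{-\omega(n)}$. Each result has a classical and a quantum reading, and the same reading applies to its hypothesis and its conclusion.

\paragraph{The Assumption.}
Fix a finite field $\F_q$ and an integer $m\ge2$ dividing $q-1$. Let
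\[
\mathcal R_n=\F_q[X_1,\dots,X_n]/(X_1^m-1,\dots,X_n^m-1).
\]
The usual choices are $(q,m)=(3,2)$ and $(4,3)$. Let $\cE_{n,t}$ be the distribution of a sum of $t$ independent uniform monomials of $\mathcal R_n$ with independent uniform nonzero coefficients. The following problem was introduced by Bombar, Couteau, Couvreur, and Ducros~\cite{BCCD23}. It is syndrome decoding for a random quasi-abelian code of length $c\,m^n$.

\begin{assumption}[Quasi-Abelian Syndrome Decoding]\label{ass:qasd}
There are constants $q,m$ as above and integers $c\ge2$, $C\ge1$ for which the following holds. Let $a_1,\dots,a_{c-1}$ be uniform in $\mathcal R_n$, and let $e_0,\dots,e_{c-1}\sim\cE_{n,t}$ with $t=n^C$, all independently. Given
\[
a_1,\dots,a_{c-1}\qquad\text{and}\qquad b=e_0+a_1e_1+\dots+a_{c-1}e_{c-1},
\]
every efficient algorithm outputs $(e_0,\dots,e_{c-1})$ with probability less than $1/2$, for all large $n$.
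\end{assumption}

In other words, for some fixed polylogarithmic number of random errors, these codes cannot be decoded in polynomial time.

\paragraph{Pseudorandom Functions.}
Our main result is the following.

\begin{theorem}[Strong PRFs in $\ACC$]\label{thm:prf}
Suppose Assumption~\ref{ass:qasd} holds, and let $r$ be the characteristic of $\F_q$. There is a distribution over polynomial-size $\AC\circ\MOD_r\circ\MOD_m$ circuits $F\colon\bits^n\to\bits$, samplable in time $\poly(n)$, such that every efficient algorithm distinguishes the truth table of $F$ from a uniform string with only negligible advantage.
\end{theorem}

For either usual choice of $(q,m)$, these are $\AC[6]$ circuits. A natural property is an efficient test that accepts a $2^{-O(n)}$ fraction of all truth tables and rejects those of small circuits. So the theorem rules out natural proofs against $\ACC$.

\paragraph{Limitations of Learners.}
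We next determine the cost of learning $\ACC$ at every advantage.

\begin{theorem}[Optimal Hardness of Learning $\ACC$]\label{thm:learning}
Suppose Assumption~\ref{ass:qasd} holds, and let $F$ be as in Theorem~\ref{thm:prf}. Let an efficient algorithm receive the truth table of $F$ and output a circuit $h$ with a description of $|h|$ bits. Except with negligible probability,
\[
\agr(F,h)\le\frac12+2\sqrt{\frac{|h|+n^2}{2^n}}.
\]
Consequently, for some fixed modulus, depth, and polynomial size bound, every algorithm that learns the corresponding $\ACC$ circuits to agreement $1/2+\gamma$ with probability $2^{-O(n)}$ takes time at least $\gamma^22^n/4-n^2$ for all large $n$. This holds with membership queries, and in the quantum reading with quantum membership queries and quantum circuits as hypotheses.
\end{theorem}

Hence no learner for $\ACC$ satisfies~\eqref{eq:nontrivial}, and polynomial time gives advantage at most $\poly(n)\cdot2^{-n/2}$. Under the assumption, this answers the question of~\cite{Oli26} for $\ACC$ in the negative. It also answers the question of~\cite{GNO26} in the negative, since every $\ACC$ function is $1/n$-approximated by a torus polynomial of polylogarithmic degree~\cite{BHLR19}. Some assumption is unavoidable short of proving $\mathsf P\ne\mathsf{NP}$, because $\mathsf P=\mathsf{NP}$ makes all polynomial-size circuits learnable. Our results do not address $\TC_2$.

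The conditional separations between quantum and classical learning in~\cite{Oli26} use restrictions of a strong PRF as their concepts. Under the classical reading of Assumption~\ref{ass:qasd}, they therefore hold for concept classes inside $\ACC$.

\paragraph{Amplification.}
The main step in the proof of Theorem~\ref{thm:prf} is a general transformation that needs no algebraic structure. Say that a random function $f$ is \emph{$(p,\theta)$-pseudorandom} if its values on a random subset of $\bits^n$ of density $p$ look like independent bits of mean $\theta$. Section~\ref{sec:prelim} gives the formal definition.

\begin{theorem}[From Dense Samples to Full Truth Tables]\label{thm:amp}
Let $p\in(0,1]$ and $\theta\in(0,1/2]$ be rational constants. There is an explicit $\AC$ circuit $\Phi$ of size $\poly(n)$ and depth $O(1+\log(1/p))$ with the following property. If $f$ is $(p,\theta)$-pseudorandom and $f_1,f_2,\dots$ are independent copies of $f$, then
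\[
F(x)=\Phi(f_1(x),f_2(x),\dots)
\]
is $(1,1/2)$-pseudorandom.
\end{theorem}

\begin{remark}[On the Assumption]
Quasi-abelian syndrome decoding underlies the pseudorandom correlation generators of~\cite{BCCD23,BBCCDS24}, which take $t$ far smaller than the code length. Assumption~\ref{ass:qasd} is a subexponential form of its hardness, since it excludes time $2^{O(t^{1/C})}$. It concerns structured codes at very low noise, and we do not know how to derive it from unstructured LPN. Bouillaguet, Delaplace, Hamdad, and Vergnaud~\cite{BDHV25} broke several proposed parameter sets with $t$ comparable to $n$. We know of no efficient attack when $t$ is a large power of $n$. Appendix~\ref{app:linear} proves that, for $(q,m)=(3,2)$, every linear test has bias $\exp(-\Omega(t/n^3))$.
\end{remark}

\subsection{Techniques}

\paragraph{Forgetting the Public Randomness.}
Evaluation at $m$-th roots of unity turns $\mathcal R_n$ into a ring of functions with pointwise operations. A sparse polynomial becomes a depth-two circuit with modular gates. For motivation, suppose that $(a,as+e)$ is pseudorandom for a uniform function $a$ and sparse $s,e$. We cannot use $as+e$ as a PRF, because $a$ has no short description. But we can iterate:
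\[
z_0=a,\qquad z_j=z_{j-1}s_j+e_j.
\]
Every $z_j$ is pseudorandom, by induction. Also, $z_L(x)$ does not depend on $a(x)$ once some $s_j(x)$ is zero. For $L=n^2$, this happens at every $x$ with overwhelming probability. We may therefore replace $a$ by $0$ without changing $z_L$. What remains is
\[
z_L=\sum_{j}e_j\prod_{i>j}s_i,
\]
which has a short key and constant depth. The random function is needed only in the proof. This is the mechanism of coupling from the past~\cite{PW96}, used inside a hybrid argument.

\paragraph{Increasing the Density.}
For larger $c$, the same iteration would multiply matrices, and we could no longer evaluate it in constant depth. We keep only the following consequence of the assumption: a sparse polynomial looks random on a random set of small constant density. We then use the one-bit recursion $z_j=\NOR(z_{j-1},f_j)$. It reads $f_j(x)$ only where $z_{j-1}(x)=0$. In the hybrid where $z_{j-1}$ is truly random, these points form a random set of density at most $2/3$. The recursion also forgets its past whenever $f_j(x)=1$. Its output is a small DNF in the $f_j$, and it tolerates a sample that is $3/2$ times as dense. Constantly many rounds reach density $1$.

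\paragraph{From Search to Pseudorandomness.}
It remains to show that a distinguisher for sparse polynomials on a random set gives a decoder. A hybrid argument and an XOR lemma turn the distinguisher into an accurate predictor of one missing value. This predictor may work for only an exponentially small fraction of the patterns of observed points. We therefore decode in a much higher dimension, where each point lies in so many almost disjoint cubes that one of them shows a good pattern. Local Fourier inversion removes the remaining errors.

\subsection{Related Work}

The closest earlier work is by Boneh, Ishai, Passel\`egue, Sahai, and Wu~\cite{BIPSW18}. They conjecture that a sum modulo $3$ of random parities is a weak PRF. They also propose a depth-three strong PRF, obtained by encoding the input, whose security is a further conjecture, and they observe that it would give a natural proofs barrier for $\ACC$. For $(q,m)=(3,2)$, our basic function is essentially their weak PRF with many more parities than input bits. Our contribution is a proof that passes from random samples to the full truth table, starting from a search problem.

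Applebaum and Raykov~\cite{AR16} build PRFs from assumptions about Goldreich's function on expanders. Their subexponentially secure construction uses large majority gates. Yu and Steinberger~\cite{YS16} obtain PRFs from LPN in super-constant depth. Subexponentially secure candidates in $\AC[2]$ exist when the adversary sees only random examples~\cite{BCGIKS21} or makes few queries~\cite{BDEKRS25}. These restrictions are necessary, since $\AC[2]$ has natural proofs. Loff, Sherif, Talebanfard, and Ugazio~\cite{LSTU26} prove an unconditional barrier for natural properties that are themselves computable in $\AC$.

Several of our tools are borrowed. Functions that can be evaluated while rarely reading any given bit were studied by Benjamini, Schramm, and Wilson~\cite{BSW05}. The reduction from decoding to sparse interpolation (Lemma~\ref{lem:interp}) is the starting point of the attacks in~\cite{BDHV25}. Lemma~\ref{lem:local} is the usual isolation argument for sparse Fourier transforms, and Lemma~\ref{lem:xor} adapts Levin's proof of the XOR lemma~\cite{Lev87}. A search-to-decision reduction for quasi-abelian codes, by a different method, appears in~\cite{BCCD23}. Ours uses a single syndrome and increases the sparsity polynomially. We prove all of these lemmas in the form we need.

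\section{Preliminaries}\label{sec:prelim}

\paragraph{Circuits and Agreement.}
A $\MOD_m$ gate outputs $1$ when the sum of its inputs is divisible by $m$. Repeated wires and constant inputs are allowed. In a composition of circuit classes, the rightmost class is nearest to the inputs. We write $\agr(f,h)=\Pr[f(x)=h(x)]$, where the probability is over a uniform $x\in\bits^n$ and any randomness or measurements of $h$.

\paragraph{Indistinguishability.}
We write $X\approx Y$ if every efficient algorithm distinguishes $X$ from $Y$ with negligible advantage. All inputs are classical strings. Our reductions are uniform and only run the given algorithm repeatedly on classical inputs, so they apply to randomized and quantum algorithms alike. They also apply to non-uniform circuits. Coins of rational bias can be simulated with total statistical error $2^{-n^2}$, which we ignore.

\paragraph{Pseudorandomness on a Random Set.}
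A \emph{$p$-random subset} of a set contains each element independently with probability $p$. Let $R_\theta\colon\bits^n\to\bits$ have independent values of mean $\theta$. A random function $f\colon\bits^n\to\bits$ is \emph{$(p,\theta)$-pseudorandom} if its truth table is efficiently samplable and
\[
(S,f|_S)\approx(S,R_\theta|_S),
\]
where $S$ is an independent $p$-random subset of $\bits^n$. By subsampling, this implies $(p',\theta)$-pseudorandomness for every rational $p'\le p$.

\paragraph{Sparse Polynomials as Functions.}
Fix $\zeta\in\F_q$ of order $m$. Evaluation at the points $(\zeta^{x_1},\dots,\zeta^{x_n})$ is a ring isomorphism from $\mathcal R_n$ to the ring of all functions $\Z_m^n\to\F_q$. It is efficiently computable in both directions, and we identify the two rings. A uniform element of $\mathcal R_n$ has independent uniform values. A sample from $\cE_{n,t}$ is the function
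\begin{equation}\label{eq:sparse}
e(x)=\sum_{j=1}^t\alpha_j\,\zeta^{\ip{k_j}{x}},
\end{equation}
with independent uniform $\alpha_j\in\F_q^*$ and $k_j\in\Z_m^n$. We regard $\bits^n$ as a subset of $\Z_m^n$.

\section{From Dense Samples to Full Truth Tables: Proof of Theorem~\ref{thm:amp}}

\subsection{Increasing the Density}

\begin{lemma}[Density Amplification]\label{lem:step}
Let $f$ be $(p,\theta)$-pseudorandom, with $p,\theta$ as in Theorem~\ref{thm:amp}. Let $L=n^2$, let $f_1,\dots,f_L$ be independent copies of $f$, and define pointwise
\[
z_0=0,\qquad z_j=\NOR(z_{j-1},f_j).
\]
Then $z_L$ is $(p',\theta')$-pseudorandom, where
\[
p'=\min\{1,3p/2\},\qquad \theta'=\frac{1-\theta}{2-\theta}\in[1/3,1/2).
\]
Moreover, $z_L(x)$ is a DNF with at most $L$ terms in $f_1(x),\dots,f_L(x)$.
\end{lemma}

\begin{proof}
Let $j$ be the last index with $f_j(x)=1$, or $0$ if there is none. Then $z_j(x)=0$, and the later values alternate. So $z_L(x)=1$ exactly when $L-j$ is odd. Each value of $j$ is described by one conjunction, which gives the DNF.

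Let $S$ be $p'$-random, and let $Z$ be an independent copy of $R_{\theta'}$. The choice of $\theta'$ gives
\begin{equation}\label{eq:stationary}
(1-\theta')(1-\theta)=\theta',\qquad p'':=p'(1-\theta')\le\tfrac23\,p'\le p.
\end{equation}

\paragraph{One Step.} We claim that
\begin{equation}\label{eq:onestep}
(S,\NOR(Z,f)|_S)\approx(S,Z|_S).
\end{equation}
Consider the following procedure. It receives $(T,u|_T)$, where $T$ is $p''$-random and $u$ is a function independent of $T$. It puts each $x\in T$ into $S$ with label $1-u(x)$. Independently, it puts each $x\notin T$ into $S$ with probability $p'\theta'/(1-p'')$, with label $0$.

Here $T$ plays the role of $\{x\in S:Z(x)=0\}$, and the added points play the role of $\{x\in S:Z(x)=1\}$. The output is thus distributed exactly as $(S,\NOR(Z,u)|_S)$. For $u=f$ this is the left side of~\eqref{eq:onestep}. For $u=R_\theta$, the values of $\NOR(Z,u)$ are independent bits of mean $\theta'$ by~\eqref{eq:stationary}, so we get the right side. Since $p''\le p$, the two inputs are indistinguishable. This proves the claim.

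\paragraph{Many Steps.} For $0\le j\le L$, let $H_j$ be obtained by starting from $Z$ and taking $\NOR$ with $f_{j+1},\dots,f_L$ in turn. In particular, $H_L=Z$.

Given a sample from either side of~\eqref{eq:onestep}, choose $j\in\{1,\dots,L\}$ uniformly, sample $f_{j+1},\dots,f_L$, and apply them to the labels. The left side yields $(S,H_{j-1}|_S)$, and the right side yields $(S,H_j|_S)$. By telescoping, advantage $\varepsilon$ between the two extreme hybrids gives advantage $\varepsilon/L$ in~\eqref{eq:onestep}. Hence
\begin{equation}\label{eq:many}
(S,H_0|_S)\approx(S,Z|_S).
\end{equation}

\paragraph{Forgetting the Start.} For large $n$, every $x$ satisfies $\Pr[f(x)=1]\ge\theta/2$. Otherwise a distinguisher could sample $n^2$ copies of $f$ and, with probability $1-o(1)$, find a point $x$ with $\Pr[f(x)=1]\le3\theta/4$. By testing whether $x$ is revealed with label $1$, it would have advantage at least $p\theta/4-o(1)$.

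The functions $H_0$ and $z_L$ use the same recursion with different starting values. They agree at $x$ if some $f_j(x)$ equals $1$. Therefore
\[
\Pr[H_0\ne z_L]\le2^n(1-\theta/2)^{n^2},
\]
which is negligible. So~\eqref{eq:many} holds with $z_L$ in place of $H_0$.
\end{proof}

\subsection{Iterating and Removing the Bias}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
Apply Lemma~\ref{lem:step} a total of $\lceil\log_{3/2}(1/p)\rceil$ times. The parameters remain rational constants in the required ranges. We obtain a $(1,\theta^*)$-pseudorandom function $g$, for some constant $\theta^*\in(0,1/2]$.

We remove the bias by von Neumann's method. Take independent copies $g_i,g_i'$ of $g$ for $1\le i\le n^2$. Set $F(x)=g_i(x)$ for the first $i$ with $g_i(x)\ne g_i'(x)$, and set $F(x)=0$ if there is no such $i$. This is again a DNF with $n^2$ terms.

A hybrid argument replaces the $2n^2$ copies of $g$ by independent copies of $R_{\theta^*}$. After this replacement, every $x$ has a differing pair except with probability $2^n(1-2\theta^*(1-\theta^*))^{n^2}$, which is negligible. Conditioned on this event, the values of $F$ are independent and uniform.

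Each of the constantly many stages adds constant depth and multiplies the size by $\poly(n)$.
\end{proof}

\section{Pseudorandom Functions in $\ACC$: Proof of Theorem~\ref{thm:prf}}

Fix $q,m,c,C$ from Assumption~\ref{ass:qasd}, and set
\[
p=q^{1-c},\qquad\kappa=\frac1{2c}.
\]
The goal of this section is to show that sufficiently long sparse polynomials look random on a $p$-random set.

\subsection{Technical Background}

\begin{lemma}[Interpolation Is Hard]\label{lem:interp}
Suppose Assumption~\ref{ass:qasd} holds. Let $e\sim\cE_{n,n^C}$, and let $S$ be an independent $p$-random subset of $\Z_m^n$. For all large $n$, every efficient algorithm given $(S,e|_S)$ fails to output $e$ with probability at least $\kappa$.
\end{lemma}

\begin{proof}
Given a decoding instance, let $S_0$ be the set where all $a_j$ vanish. For $i\ge1$, let $S_i$ be the set where $a_i=1$ and all other $a_j$ vanish. Each of these sets is $p$-random and independent of the errors. We have $b=e_0$ on $S_0$, and $b=e_0+e_i$ on $S_i$.

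Run an interpolation algorithm on $(S_0,b|_{S_0})$ to find $e_0$, and then on $(S_i,(b-e_0)|_{S_i})$ to find each $e_i$. If it fails with probability less than $\kappa$, a union bound shows that all $c$ answers are correct with probability greater than $1/2$.
\end{proof}

This lemma is the only place where we use Assumption~\ref{ass:qasd}. Its conclusion, for any rational constants $p,\kappa>0$, would suffice for all our results.

\begin{lemma}[Correcting a Few Errors]\label{lem:local}
Let $t\le\poly(n)$, $d=\lceil\log_2(10t)\rceil$, and $\delta_0=1/(10m^d)$. Suppose $e\in\mathcal R_n$ has at most $t$ monomials and $\tilde e$ differs from $e$ on at most a $\delta_0$ fraction of $\Z_m^n$. An efficient algorithm recovers $e$ from $\tilde e$ with probability at least $1-2^{-n}$, for large $n$.
\end{lemma}

\begin{proof}
To find the coefficient of $\zeta^{\ip kx}$, choose $x,v_1,\dots,v_d\in\Z_m^n$ uniformly. Put $x_y=x+\sum_iy_iv_i$, and compute
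\[
m^{-d}\sum_{y\in\Z_m^d}\tilde e(x_y)\,\zeta^{-\ip k{x_y}}.
\]
This makes sense because $m$ is invertible in $\F_q$. Each $x_y$ is uniform, so all the values read are correct with probability at least $9/10$.

When they are correct, the monomial with exponent $k$ contributes its coefficient. A monomial with exponent $k'\ne k$ contributes zero unless $\ip{k'-k}{v_i}=0$ for all $i$, an event of probability at most $2^{-d}$. The answer is therefore correct with probability at least $9/10-t2^{-d}\ge4/5$. For each of the $m^n$ exponents $k$, take the most frequent answer in $n^2$ trials.
\end{proof}

\begin{lemma}[A Uniform XOR Lemma]\label{lem:xor}
For each integer $r\ge2$ there is a constant $K$ for which the following holds. Suppose we can sample pairs $(u,\sigma)$, where $\sigma$ is a complex $r$-th root of unity. Let $A(u_1,\dots,u_w)$ be a probabilistic procedure whose output is $0$ or an $r$-th root of unity. Let $\beta,\delta\in(0,1)$ satisfy $w\ge K\ln(2/\beta)/\delta$.

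Using $\poly(w,1/\beta,1/\delta)$ samples, calls to $A$, and other operations, we can construct a predictor $B$ of the same complexity with this guarantee. If
\[
\bigl|\E[A(u_1,\dots,u_w)\,\sigma_1\cdots\sigma_w]\bigr|\ge\beta
\]
for independent pairs $(u_i,\sigma_i)$, then with probability at least $1/2$ the predictor satisfies $\Pr[B(u)\ne\sigma]\le\delta$.
\end{lemma}

\begin{proof}
Let $\eta=4\delta/K$. For a sequence $v=(u_1,\dots,u_i)$, define
\[
T(v)=\E[A(v,u_{i+1},\dots,u_w)\,\sigma_{i+1}\cdots\sigma_w].
\]
Then $|T(v)|\le1$, and $T(v)=\E[\sigma\,T(v,u)]$ for $i<w$. The empty sequence has $|T|\ge\beta$. By sampling, we can compute an estimate $\tilde T$ of any of these values to within $\eta\beta/10$. We use enough samples that each estimate fails with probability at most $\eta$, and that all estimates in the construction are accurate with probability at least $9/10$. Assume that they are.

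\paragraph{Construction.} Start with $v$ empty. In each round, draw $\lceil\ln(10w)/(\eta\beta)\rceil$ samples $u$. If one has $|\tilde T(v,u)|\ge(1+2\eta)|\tilde T(v)|$, append it to $v$. Stop if none does, or if $v$ has length $w-1$.

By induction $|T(v)|\ge\beta$, and each extension multiplies $|T(v)|$ by at least $1+\eta$. So there are at most $2\ln(1/\beta)/\eta<w-1$ extensions, and the length limit is never reached. Any sample with $|T(v,u)|>(1+3\eta)|T(v)|$ causes an extension. Hence, except with probability $1/10$, the final $v$ satisfies
\begin{equation}\label{eq:rare}
\Pr_u\bigl[\,|T(v,u)|>(1+3\eta)|T(v)|\,\bigr]\le\eta\beta.
\end{equation}
Let $B(u)$ be the $r$-th root of unity closest in angle to $\tilde T(v)\,\overline{\tilde T(v,u)}$.

\paragraph{Accuracy.} Put $V=\sigma\,T(v,u)/T(v)$, so that $\E[V]=1$ and $|V|\le1/\beta$. Let $G$ be the event $|V|\le1+3\eta$. By~\eqref{eq:rare}, the complement of $G$ contributes at most $\eta$ to $\E|V|$. Therefore
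\[
\E\bigl[\mathbf 1_G\cdot(1+3\eta-\operatorname{Re}V)\bigr]\le4\eta,
\]
and the quantity inside the expectation is nonnegative.

Let $\xi=(1-\cos(\pi/(2r)))/2$. By Markov's inequality, except with probability $\eta+4\eta/\xi$, both $G$ and $\operatorname{Re}V\ge1-\xi$ hold. For $3\eta\le\xi$, these conditions imply $|\arg V|\le\pi/(2r)$ and $|T(v,u)|\ge\beta/2$. So $T(v)\overline{T(v,u)}$ is within angle $\pi/(2r)$ of $\sigma$. Accurate estimates change this angle by $O(\eta)$, and then $B(u)=\sigma$ provided $K$ is large. The total error is at most $2\eta+4\eta/\xi$, which is at most $\delta$ for large $K$.
\end{proof}

\subsection{From Search to Pseudorandomness}

\begin{theorem}[Sparse Polynomials on a Random Set]\label{thm:weak}
Suppose Assumption~\ref{ass:qasd} holds. There is a function $t'(\ell)\le\poly(\ell)$, computable in time $\poly(\ell)$, such that
\[
(Q,g|_Q)\approx(Q,U|_Q).
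\]
Here $g\sim\cE_{\ell,t'(\ell)}$, the set $Q\subseteq\bits^\ell$ is $p$-random, and $U\colon\bits^\ell\to\F_q$ is uniform. Efficiency and negligibility are measured with respect to $\ell$.
\end{theorem}

\begin{proof}
Let $n=\ell^3$ and $t=n^C$. Take $\delta_0$ from Lemma~\ref{lem:local}, and set
\[
\delta=\frac{\kappa\delta_0}{12q},\qquad w=\lceil\ell^2/\delta\rceil,\qquad t'=wt.
\]
Since $m$ is constant, $1/\delta_0\le\poly(t)$ and so $t'\le\poly(\ell)$. Note that $g$ is a sum of $w$ independent samples from $\cE_{\ell,t}$.

Suppose an algorithm $D$ runs in time $2^{O(\ell)}$ and has advantage at least $\varepsilon=2^{-a\ell}$ for some constant $a$ and infinitely many $\ell$. For all large such $\ell$, we will interpolate $\cE_{n,t}$ with failure probability less than $\kappa$, contradicting Lemma~\ref{lem:interp}.

\paragraph{Step 1: A Weak Predictor.} Order $\bits^\ell$ lexicographically. For a point $y^*$ and a nontrivial additive character $\psi\colon\F_q\to\mathbb C$, define a procedure $A_{y^*,\psi}$ as follows. It receives a set $P\subseteq\{y:y<y^*\}$ with labels in $\F_q$. It adds $y^*$ with a uniform label $s$, and adds each later point with probability $p$, with a uniform label. It then runs $D$ on the result and outputs $D\cdot\overline{\psi(s)}$.

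Consider the hybrids that replace the labels from $g$ by uniform labels one point at a time, starting from the last point. Every function $\varphi$ on $\F_q$ satisfies
\[
\varphi(s_0)-\E_s[\varphi(s)]=\sum_{\psi\ne1}\E_s\bigl[\varphi(s)\overline{\psi(s)}\bigr]\psi(s_0).
\]
So the two hybrids that differ at $y^*$ have acceptance probabilities differing by
\[
p\sum_{\psi\ne1}\E\bigl[A_{y^*,\psi}(P,g|_P)\,\psi(g(y^*))\bigr],
\]
where $P$ is a $p$-random subset of $\{y:y<y^*\}$. Let $\beta=\varepsilon/(2q2^\ell)$. For some pair $(y^*,\psi)$, the displayed expectation has absolute value at least $2\beta$. For that pair, with probability at least $\beta$ the set $P$ is \emph{good}, meaning that
\begin{equation}\label{eq:good}
\bigl|\E\bigl[A_{y^*,\psi}(P,g|_P)\,\psi(g(y^*))\;\big|\;P\bigr]\bigr|\ge\beta.
\end{equation}

\paragraph{Step 2: An Accurate Predictor.} Given any triple $(y^*,\psi,P)$, apply Lemma~\ref{lem:xor} to the pairs
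\[
(u,\sigma)=\bigl(e'|_P,\ \psi(e'(y^*))\bigr),\qquad e'\sim\cE_{\ell,t},
\]
and the procedure $A_{y^*,\psi}(P,u_1+\dots+u_w)$. The condition on $w$ holds for large $\ell$, because $\ln(2/\beta)=O(\ell)$. Since $\psi$ turns sums into products, \eqref{eq:good} is exactly the correlation hypothesis of the lemma.

Test the resulting predictor on $\lceil n^2/\delta^2\rceil$ fresh pairs, and \emph{accept} it if its empirical error is at most $2\delta$. By Hoeffding's inequality, a good triple yields an accepted predictor with probability at least $1/3$. For any triple, a predictor with error above $3\delta$ is accepted with probability at most $2^{-n^2}$. This step takes time $2^{O(\ell)}$.

\paragraph{Step 3: Finding a Good Pattern.} We are now given $(S,e|_S)$ as in Lemma~\ref{lem:interp}. Fix $x^*\in\Z_m^n$. For $y^*\in\bits^\ell$ and $z\in\bits^{\ell^2-1}$, define
\[
M_zv=(v,z_1v,\dots,z_{\ell^2-1}v)\in\Z_m^n,\qquad
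\phi(y)=x^*+M_z(y-y^*),
\]
and let $P=\{y<y^*:\phi(y)\in S\}$. Run Step~2 for every $(y^*,\psi,z)$, and keep the first accepted predictor $B$ together with its data.

The map $(z,v)\mapsto M_zv$ is injective on pairs with $v\ne0$. So for fixed $y^*$, the sets $P$ arising from different $z$ are independent and $p$-random. Considering only the pair $(y^*,\psi)$ from Step~1, the probability that nothing is accepted is at most
\[
(1-\beta/3)^{2^{\ell^2-1}}\le2^{-n-1}.
\]
There are at most $q2^{\ell^2+\ell}$ trials in total. Hence, except with probability $2^{-n}$, we obtain a predictor $B$ with error at most $3\delta$. Its selection depends only on $S$ and our own coins, and is therefore independent of $e$.

\paragraph{Step 4: Predicting $e(x^*)$.} For $\lambda\in\F_q^*$, Equation~\eqref{eq:sparse} gives
\[
\lambda e(\phi(y))=\sum_{j=1}^t\Bigl(\lambda\alpha_j\zeta^{\ip{k_j}{x^*-M_zy^*}}\Bigr)\zeta^{\ip{M_z^{\mathsf T}k_j}{y}}.
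\]
The first block of $M_z$ is the identity, so the vectors $M_z^{\mathsf T}k_j$ are independent and uniform. Given the $k_j$, the coefficients in parentheses are independent and uniform in $\F_q^*$. Thus $\lambda e\circ\phi$ has distribution $\cE_{\ell,t}$.

We know this function on $P$, and $\phi(y^*)=x^*$. So $B$ predicts $\psi(\lambda e(x^*))$ with error at most $3\delta$. Since $\psi$ is nontrivial, these $q-1$ values determine $e(x^*)$. The resulting guess is wrong with probability at most $3(q-1)\delta+2^{-n}\le3q\delta$.

\paragraph{Step 5: Recovering $e$.} Carry out Steps~3 and~4 for every $x^*$ to obtain a table $\tilde e$. This takes time $m^n2^{O(\ell^2)}=2^{O(n)}$. By Markov's inequality, $\tilde e$ differs from $e$ on more than a $\delta_0$ fraction of the points with probability at most $3q\delta/\delta_0=\kappa/4$. Lemma~\ref{lem:local} now recovers $e$ with total failure probability at most $\kappa/4+2^{-n}<\kappa$. This is the required contradiction.
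\end{proof}

\subsection{The Circuits}

\begin{proof}[Proof of Theorem~\ref{thm:prf}]
Let $g\sim\cE_{n,t'(n)}$, and for $x\in\bits^n$ let $f(x)=1$ exactly when $g(x)=0$. By Theorem~\ref{thm:weak}, applied in dimension $n$, the function $f$ is $(p,1/q)$-pseudorandom. Theorem~\ref{thm:amp} gives a $(1,1/2)$-pseudorandom function $F$ that is an $\AC$ combination of $\poly(n)$ independent copies of $f$.

To compute $f$, write
\[
g(x)=\sum_{j=1}^{t'}\sum_{s\in\Z_m}\alpha_j\zeta^s\cdot\mathbf 1\bigl[\ip{k_j}x\equiv s\pmod m\bigr].
\]
Each indicator is one $\MOD_m$ gate. In a basis of $\F_q$ over $\F_r$, each coordinate of $g(x)$ is an $\F_r$-linear combination of these indicators, so one $\MOD_r$ gate tests whether it vanishes. The function $f$ is the conjunction of these constantly many tests.

Hence $F$ has an $\AC\circ\MOD_r\circ\MOD_m$ circuit of fixed depth and polynomial size. Its key is the list of all coefficients $\alpha_j$ and exponents $k_j$, and the circuit can be sampled in time $\poly(n)$.
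\end{proof}

\section{Limitations of Learners: Proof of Theorem~\ref{thm:learning}}

\begin{proof}
Let $N=2^n$ and $\tau(h)=\sqrt{(|h|+n^2)/N}$. First consider a uniformly random target $R$. For a fixed circuit $h$, whether deterministic, randomized, or quantum, $\agr(R,h)$ is the average of $N$ independent variables in $[0,1]$, each of mean $1/2$. Hoeffding's inequality and a union bound over descriptions give
\begin{equation}\label{eq:random}
\Pr_R\bigl[\exists h:\ \agr(R,h)\ge1/2+\tau(h)\bigr]\le\sum_{s\ge0}2^se^{-2(s+n^2)}\le2e^{-2n^2}.
\end{equation}

Given a truth table, our distinguisher runs the algorithm to obtain $h$. It estimates the agreement of $h$ with the table to within $N^{-1/2}\le\tau(h)/2$, with failure probability $2^{-n^2}$, using $O(n^2N)$ evaluations of $h$. It accepts if the estimate is at least $1/2+3\tau(h)/2$.

This distinguisher is efficient. By~\eqref{eq:random}, it accepts a uniform table with negligible probability. By Theorem~\ref{thm:prf}, the same holds for the table of $F$. But whenever $\agr(F,h)>1/2+2\tau(h)$, it accepts unless the estimate fails. This proves the first assertion.

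Now consider a learner with running time $T$. We may clock it at $2^n$ steps, since the claimed bound is below $2^n$. Given the truth table, we can simulate its examples and membership queries, classical or quantum, in time $2^{O(n)}$. Its hypothesis satisfies $|h|\le T$. If it reaches agreement $1/2+\gamma$ with probability $2^{-O(n)}$ on every circuit in the support of $F$, then the first assertion forces $\gamma\le2\sqrt{(T+n^2)/N}$ for large $n$. Equivalently, $T\ge\gamma^2N/4-n^2$.
\end{proof}

\appendix

\section{Security Against Linear Tests}\label{app:linear}

Many attacks on decoding problems amount to finding a biased linear function of the syndrome. We show that, in the parameter range of Assumption~\ref{ass:qasd}, all such functions have negligible bias when $(q,m)=(3,2)$ and $C\ge5$. This is evidence for the assumption and is not used in the proofs above. Let $\omega=e^{2\pi i/3}$.

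\begin{proposition}
Let $(q,m)=(3,2)$ and $c\ge2$. There is an absolute constant $K$ such that, with probability $1-2^{-\Omega(n^3)}$ over $a_1,\dots,a_{c-1}$, every nonzero $v\colon\F_2^n\to\F_3$ satisfies
\[
\Bigl|\E_{e_0,\dots,e_{c-1}\sim\cE_{n,t}}\bigl[\omega^{\sum_xv(x)b(x)}\bigr]\Bigr|\le\exp\Bigl(-\frac t{Kn^3}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $\eta=1/(Kn^3)$ and $\hat v(k)=\sum_xv(x)(-1)^{\ip kx}\in\F_3$. Call $v$ \emph{thin} if $\hat v$ is nonzero on less than an $\eta$ fraction of $\F_2^n$. Let $v\ne0$ be thin, with support size $s$.

\paragraph{Thin Functions Have Large Support.} The characters indexed by the support of $v$ span a translation-invariant space of dimension $s$ that contains $\hat v$. There is a set $I$ of $s$ points on which no nonzero member of this space vanishes identically. So $\hat v$ is nonzero somewhere on every translate of $I$, and hence on at least a $1/s$ fraction of all points. It follows that $s>Kn^3$.

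\paragraph{There Are Few Thin Functions.} We describe $v$ by a sketch in the style of~\cite{CCF02}. Let $d=\lceil\log_2(4s)\rceil$ and $L=10n$. Choose uniform matrices $A_1,\dots,A_L\in\F_2^{d\times n}$, and put
\[
v_i(u)=\sum_{x:A_ix=u}v(x).
\]
For each $x$, we have $v_i(A_ix)=v(x)$ with probability at least $3/4$. By Hoeffding's inequality, a majority vote over $i$ recovers every value of $v$ with probability at least $1-2^ne^{-L/8}>1/2$.

By Fourier inversion, $v_i$ is determined by the values $\hat v(A_i^{\mathsf T}y)$ for $y\in\F_2^d$. For $y\ne0$, the point $A_i^{\mathsf T}y$ is uniform. So the expected number of pairs $(i,y)$ with a nonzero value is at most $L(1+8\eta s)\le9L\eta s$. By Markov's inequality, some choice of the matrices both recovers $v$ and has at most $18L\eta s$ nonzero values.

The matrices and the list of these values take $O(n^3+\eta sn^2)=O(s/K)$ bits. For large $K$, there are therefore at most $2^{s/2}$ thin functions with support size $s$.

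\paragraph{Conclusion.} There are at most $4\cdot2^s$ pairs $(v,v')$ of thin functions in which $v$ has support size $s$ and $v'$ has support size at most $s$. Each satisfies $a_1v=v'$ with probability at most $3^{-s}$. Summing over $s>Kn^3$, we find that except with probability $2^{-\Omega(n^3)}$, there is no nonzero $v$ for which both $v$ and $a_1v$ are thin.

The expectation in the statement is a product of $c$ factors, one for each $e_i$, and each has absolute value at most $1$. The first two factors correspond to $u=v$ and $u=a_1v$. If $\hat u$ is nonzero on a fraction $\eta_u\ge\eta$ of the points, its factor has absolute value $|1-3\eta_u/2|^t\le e^{-\eta t}$.
\end{proof}

\end{document}
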